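\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[all]{xy}
\usepackage[margin=27mm]{geometry}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\UU}{\mathrm{U}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\C}{\mathbb{C}}\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\bs}{\backslash}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[The Plancherel problem]{The Plancherel problem for
$\Sp_{2n}\times\Sp_{2m}\bs\Sp_{2n+2m}$ and $\GL_N\bs\SO_{2N}$}
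\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a Hilbert space form of the see-saw identity and combine it with a
Radon transform to decompose $L^2(X)$ for the $p$-adic symmetric spaces
$\Sp_{2n}\times\Sp_{2m}\bs\Sp_{2n+2m}$, $\GL_N\bs\SO_{2N}$ and
$\Sp_{2n}\bs\UU_{n,n}$, in every rank. This proves the local conjecture of
Sakellaridis and Venkatesh for these spaces and classifies their discrete series.
\end{abstract}
\maketitle
\subsection*{Keywords} theta lifts, see-saw identities, symmetric spaces, Plancherel formula
\subsection*{MSC(2020)} 22E50$\cdot$11F27$\cdot$11F70$\cdot$43A85
\tableofcontents

\section{Introduction}

Let $F$ be a $p$-adic field with uniformizer $\varpi$ and residue field of order
$q$. We identify algebraic groups with their groups of $F$-points. Let $X=H\bs G$
be a symmetric space. The representations that contribute to $L^2(X)$ are
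$H$-distinguished, but many distinguished representations do not contribute. The
Plancherel problem asks which ones do, and with which measure. The general theory
\cite{SV,Del} reduces it to the discrete series of $X$ and of smaller symmetric
spaces, but does not determine those.

Suppose that $G$ is split and that $X$ has no spherical root of type N.
Sakellaridis and Venkatesh attach to $X$ a dual group $\check G_X$ and a map
$\iota_X:\check G_X\times\SL_2(\C)\to\check G$. They conjecture
\cite[Conjecture 16.2.2]{SV} that
\[
L^2(X)\cong\int^\oplus\mathcal H_\phi\,d\mu(\phi).
\]
Here $\phi$ runs over the tempered parameters with values in $\check G_X$, the
measure $\mu$ lies in the natural class, and $\mathcal H_\phi$ is a possibly
empty sum of members of the Arthur packet of $\iota_X\circ(\phi\times\mathrm{id})$.
The classical symmetric spaces to which this applies are the groups themselves,
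the spheres $\SO_{N-1}\bs\SO_N$, and four families:
\begin{equation}\label{four}
\Sp_{2n}\bs\GL_{2n},\quad \GL_n\times\GL_m\bs\GL_{n+m},\quad
\Sp_{2n}\times\Sp_{2m}\bs\Sp_{2n+2m},\quad \GL_N\bs\SO_{2N}.
\end{equation}
Gan and Gomez \cite{GG} treated the spheres and other spaces of low rank. Lapid
and Offen \cite{LO} treated the first family, and Duhamel \cite{Duh} the second
for $m=n$; see Remark \ref{AIII} for $m\ne n$. To our knowledge the last two
families were open beyond low rank. This paper settles both, together with the
quasi-split unitary form of the first.

We write $\nu=|\det|$ for the normalized absolute value of the determinant, and
$\times,\rtimes$ for normalized parabolic induction. Let $\cS(Z)$ be the space of
locally constant compactly supported functions on $Z$. Let $E/F$ be a quadratic
field extension, and let $Y=M_H\bs M$ be one of
\[
\GL_n(F)\times\GL_n(F)\bs\GL_{2n}(F),\qquad \GL_n(F)\bs\GL_n(E).
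\]
Let $\cT$ be the set of irreducible tempered representations $\tau$ of $M$ whose
parameter $\phi_\tau$ is symplectic, respectively conjugate-orthogonal. Call
$\tau$ \emph{discrete} if $\phi_\tau$ is a sum of distinct irreducible parameters
of that type. The set $\cT$ is a countable union of families
\[
\tau_0\times\prod_{j=1}^k(\delta_j\nu^{it_j}\times\delta_j^*\nu^{-it_j}),
\qquad t_j\in\mathbb R,
\]
where $\tau_0$ is discrete, the $\delta_j$ are square-integrable, and $*$ is the
dual, respectively the conjugate dual. The Lebesgue measures on these families
define the natural measure class. Its atoms are the discrete $\tau$. We start from
the following known result.

\begin{thm}[Duhamel \cite{Duh}; Beuzart-Plessis \cite{BP}]\label{known}
One has $L^2(Y)\cong\int_\cT^\oplus\tau\,d\mu(\tau)$, with $\mu$ in the natural class.
\end{thm}

\begin{rem}
The space $\Hom_{M_H}(\tau,\C)$ has dimension at most one \cite{JR,Fli}. The
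theorem provides, for almost all $\tau$, a generator $\ell_\tau$ with the
following property. Put $i_\tau(v)(a)=\ell_\tau(\tau(a)v)$, and let
$p_\tau:\cS(Y)\to\tau$ be the adjoint of $i_\tau$. Then
\begin{equation}\label{PY}
\ip{\xi,\xi'}=\int_\cT\ip{p_\tau\xi,p_\tau\xi'}\,d\mu(\tau),\qquad\xi,\xi'\in\cS(Y).
\end{equation}
We fix $\mu$ and the $\ell_\tau$ from now on.
\end{rem}

In the next theorem orthogonal groups are split. The first space $Y$ is used in
(i)--(iii), and the second in (iv).

\begin{thm}\label{main}
Let $n\geq1$. Let $X=H\bs G$ and the standard module $I_\tau$ of $G$ be one of the following.
\begin{enumerate}[(i).]
\item $X=\Sp_{2n}\times\Sp_{2m}\bs\Sp_{2n+2m}$ with $m\geq n$, and
$I_\tau=\nu^{m-n}\times\cdots\times\nu^2\times\nu\times\tau\nu^{1/2}\rtimes\one$,
where the first $m-n$ factors are characters of $\GL_1$.
\item $X=\GL_{2n}\bs\SO_{4n}$, and $I_\tau=\tau\nu^{1/2}\rtimes\one$. The
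induction is from the stabilizer of a Lagrangian that meets each of the two
Lagrangians defining $H$ in dimension $n$.
\item $X=\GL_{2n+1}\bs\SO_{4n+2}$, and $I_\tau=\tau\nu^{1/2}\rtimes\one_{\SO_2}$.
\item $X=\Sp_{2n}(F)\bs\UU_{n,n}(E/F)$, and $I_\tau=\tau\nu^{1/2}\rtimes\one$.
\end{enumerate}
Then the Langlands quotient $\pi_\tau$ of $I_\tau$ is unitarizable for almost all $\tau$, and
\[
L^2(X)\cong\int_\cT^\oplus\pi_\tau\,d\mu(\tau).
\]
\end{thm}

Thus every $\mathcal H_\phi$ in the conjecture can be taken to be one explicit
irreducible representation; see Corollary \ref{cor}.

We refer to (i) with $m=n$, (ii) and (iv) as the \emph{Siegel cases} (Sp), (SO)
and (U). In these cases we also compute the Plancherel density. There is a Siegel
parabolic subgroup $P=MU$ of $G$ such that $H\cap P=M_HU_H$ is parabolic in $H$
and $M_H\bs M=Y$; see \S\ref{spaces}. Put $I(\tau,s)=\Ind_P^G\tau\nu^s$. For
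$f\in\cS(X)$ define the Radon transform
\begin{equation}\label{radon}
Rf(g)(a)=\delta_P^{-1/2}\nu^{1/2}(a)\int_{U_H\bs U}f(uag)\,du,\qquad g\in G,\ a\in M,
\end{equation}
and put $R_\tau f(g)=p_\tau(Rf(g))$. Then $R_\tau f\in I(\tau,-\frac12)$.

Choose $w_0\in H$ normalizing $M$ and taking $P$ to its opposite. By the
(conjugate) self-duality of $\tau$ and the uniqueness of $\ell_\tau$, there is a
unique isomorphism $\iota:\tau\circ\mathrm{Ad}(w_0)\to\tau$ with
$\ell_\tau\circ\iota=\ell_\tau$. The standard intertwining operator
\[
J_\tau:I(\tau,\tfrac12)\to I(\tau,-\tfrac12),\qquad
J_\tau v(g)=\iota\int_Uv(w_0ug)\,du,
\]
has image $\pi_\tau$. Let $\ip{\,,\,}$ also denote the invariant sesquilinear
pairing between its source and target.

\begin{thm}\label{explicit}
In the Siegel cases, $R_\tau f\in\pi_\tau$ for almost all $\tau$. There is a
constant $c>0$, depending only on the Haar measures and $w_0$, such that
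\[
\ip{f,f'}=c\int_\cT\ip{J_\tau^{-1}R_\tau f,\,R_\tau f'}\,d\mu(\tau),\qquad f,f'\in\cS(X).
\]
The integrand is independent of the choice of preimage under $J_\tau$.
\end{thm}

The method comes from Lu's work on $\SL_1(D)$-distinction \cite{Lu}. There the
theta lift of the trivial representation of $H$ is a degenerate principal series.
A see-saw identity moves the distinction problem to the other member of the dual
pair, where the open orbit on a flag variety produces a new period. For a single
representation one must also control the boundary orbits. We apply the same idea
to all of $L^2(X)$ at once. The boundary orbits then have measure zero and play no
role. Two see-saw pairs give the transfers
\[
\Sp_{2n}\times\Sp_{2n}\bs\Sp_{4n}\ \rightsquigarrow\ \GL_{2n+1}\bs\SO_{4n+2},
\qquad
\GL_{2n}\bs\SO_{4n}\ \rightsquigarrow\ \Sp_{2n}\times\Sp_{2m}\bs\Sp_{2n+2m}.
\]
The Radon transform supplies the starting point. It also constructs part of the
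spectrum of $\GL_{2n}\bs\SO_{4n}$, and the first transfer shows that this part is
everything.

\begin{rem}
Several ingredients are due to others. Invariant forms on $I(\tau,\frac12)$ and
its Langlands quotient were studied in \cite{GRS,JNQ}. The successive Fourier
transforms of \S\ref{whit} underlie the model transitions of Lapid--Mao \cite{LM}
and Morimoto \cite{Mor}. Such unfoldings were used to obtain Plancherel formulas
in \cite{SV,BP,LO}, and \cite{LO} is the closest predecessor of Theorem
\ref{explicit}. The integrals \eqref{Z} are those of Li \cite{Li}. Theta
correspondences were applied to other Plancherel problems in \cite{GG,Sak,GW}.
\end{rem}

The paper is arranged as follows. Section 2 proves the see-saw identity for
$L^2$-spaces. Section 3 studies the Radon transform and proves Theorems
\ref{main} and \ref{explicit}. It ends with a table of the Arthur parameters.

\section{The Local Theta Correspondences}

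Sesquilinear forms are linear in the first variable. A unitarizable
representation and its completion are denoted by the same letter. For a manifold
$Z$ we regard $L^2(Z)$ as a space of half-densities, so no invariant measure is
needed. We use Casselman's criterion \cite{Wal} in the following form.
\begin{itemize}
\item[(T)] Let $\tau$ be a tempered representation of
$\GL(\Lambda_0\oplus\Lambda_1)$. For $t\in F^\times$ let $z_t$ act by $t$ on
$\Lambda_0$ and by $1$ on $\Lambda_1$. The normalized Jacquet module of $\tau$ for
the stabilizer of $\Lambda_0$ has no nonzero quotient on which $z_t$ acts by
$|t|^s$ with $s<0$.
\end{itemize}

Let $\dim V=4n$ and $\dim W=2d$. We consider two pairs $G'\times G$.
\begin{enumerate}[(I).]
\item $V$ is symplectic, $W$ is split quadratic, and $d=2n+1$. Here $G'=\Sp(V)$
is the group of case (Sp), and $G=\SO(W)$ is the group of case (iii).
\item $V$ is split quadratic, $W$ is symplectic, and $d=n+m$. Here $G'=\SO(V)$ is
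the group of case (SO), and $G=\Sp(W)$ is the group of case (i).
\end{enumerate}
The symbols $H',I'_\tau,\pi'_\tau$ refer to $G'$. Thus $H'$ preserves both
summands of a decomposition $V=V^+\oplus V^-$. It equals
$\Sp(V^+)\times\Sp(V^-)$ in (I) and $\GL(V^+)$ in (II).

Let $\omega$ be the smooth Weil representation of $G'\times G$ \cite{MVW}. For any
Lagrangian $\Lambda\subset V$ it has a model on $\cS(\Hom(\Lambda,W))$, in which
\begin{equation}\label{model}
\omega(a,g)\Phi(x)=|\det a|^d\,\Phi(g^{-1}xa),\qquad a\in\GL(\Lambda),\ g\in G.
\end{equation}
The unipotent radical of the stabilizer of $\Lambda$ acts at $x$ through the
character given by the pull-back under $x$ of the form on $W$. The same
description holds with $V$ and $W$ exchanged. The next lemma uses an extreme case
of Kudla's filtration \cite{Kud}.

\begin{lem}\label{theta}
For $\tau\in\cT$, the $G$-module $(\omega\otimes\pi'_\tau)_{G'}$ is a quotient of $I_\tau$.
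\end{lem}

\begin{proof}
We may replace $\pi'_\tau$ by $I'_\tau$, which is induced from the stabilizer of a
Lagrangian $\Lambda$. Let $\mathcal N\subset\Hom(\Lambda,W)$ consist of the maps
with totally isotropic image. By Frobenius reciprocity and \eqref{model},
\[
(\omega\otimes I'_\tau)_{G'}\cong(\cS(\mathcal N)\otimes\tau\nu^e)_{\GL(\Lambda)}.
\]
Here $\GL(\Lambda)$ acts on $\cS(\mathcal N)$ by translation, and $e=n+1$ in (I),
$e=m+1$ in (II).

Stratify $\mathcal N$ by rank. The stratum of rank $k<2n$ fibres over the
Grassmannian of kernels $\Lambda_0$. The unipotent radical of the stabilizer of
$\Lambda_0$ and the elements $z_t$ act trivially on the fibre over $\Lambda_0$. If
this stratum had nonzero coinvariants, the normalized Jacquet module of $\tau$
would have a quotient on which $z_t$ acts by $|t|^{(2n-k)(k/2-e)}$. This
contradicts (T).

Hence the coinvariants of the open stratum $k=2n$ surject onto those of
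$\cS(\mathcal N)$. They form the unnormalized induction of
$\tau\nu^e\boxtimes\one$ from the stabilizer in $G$ of an isotropic subspace of
dimension $2n$. The modulus character of that stabilizer is $\nu^{2e-1}$. We
obtain $\tau\nu^{1/2}\rtimes\one_{\SO_2}=I_\tau$ in (I), and
$\tau\nu^{1/2}\rtimes\one_{\Sp_{2l}}$ in (II), where $l=m-n$.

It remains to treat $l>0$. The representation $\one_{\Sp_{2l}}$ is a quotient of
$\zeta\rtimes\one$, where $\zeta$ is the character $\nu^{(l+1)/2}$ of $\GL_l$. In
turn $\zeta$ is a quotient of $\nu^l\times\cdots\times\nu$. Let $\delta$ be
essentially square-integrable with segment $\Delta$. By
\cite[Th\'eor\`eme 3.1]{BLM}, $\delta\times\zeta$ is irreducible unless $\Delta$
and $[\nu,\nu^l]$ are disjoint and their union is a segment. The segments of
$\tau\nu^{1/2}$ are centred at $\frac12$, so they neither end at $\nu^0$ nor begin
at $\nu^{l+1}$. Therefore $\tau\nu^{1/2}\times\zeta\cong\zeta\times\tau\nu^{1/2}$,
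and the lemma follows.
\end{proof}

\subsection{Direct integrals}
In this subsection $G$ is any group in Theorem \ref{main}. Let $\mathfrak z$ be its
Bernstein centre and $\chi(\tau)$ the infinitesimal character of $I_\tau$. Write
$z(\tau)$ for the value of $z\in\mathfrak z$ at $\chi(\tau)$.

The Borel map $\chi$ is injective. Indeed, $\chi(\tau)$ determines the multiset
$\nu^{1/2}S+\nu^{-1/2}S$, where $S$ is the cuspidal support of $\tau$. This
determines $S$, by induction from the largest exponent, and $S$ determines the
tempered representation $\tau$. Moreover $\chi(\tau)$ is its own Hermitian dual.
Hence $z^*(\tau)=\overline{z(\tau)}$, where $z^*$ is the adjoint of $z$.

\begin{lem}\label{sep}
Let $b\in L^1(\cT,\mu)$. If $\int z(\tau)b(\tau)\,d\mu=0$ for all
$z\in\mathfrak z$, then $b=0$ almost everywhere. If
$\int|z(\tau)|^2b(\tau)\,d\mu\geq0$ for all $z$, then $b\geq0$ almost everywhere.
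\end{lem}

\begin{proof}
The set $\chi(\cT)$ has compact closure in each component of the Bernstein
variety. By the Stone--Weierstrass theorem, the regular functions on the component
are dense in the continuous functions on this closure. So the measure
$\chi_*(b\mu)$ is zero, respectively positive. An injective Borel map of standard
Borel spaces is a Borel isomorphism onto its image, so the same holds for $b\mu$.
\end{proof}

\begin{lem}\label{rec}
Let $D$ be a smooth $G$-module of countable dimension with an invariant positive
semidefinite Hermitian form. Suppose that $B_\tau$ are invariant sesquilinear
forms on $D$, defined for almost all $\tau$, such that
\begin{enumerate}[(a).]
\item $(x,y)=\int_\cT B_\tau(x,y)\,d\mu(\tau)$, with absolute convergence;
\item $D_\tau=D/\{x:B_\tau(x,D)=0\}$ is a quotient of $I_\tau$.
\end{enumerate}
Put $A=\{\tau:B_\tau\neq0\}$. Then for almost all $\tau\in A$ the form $B_\tau$ is
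Hermitian and positive semidefinite, and $D_\tau\cong\pi_\tau$. The maps
$D\to D_\tau$ identify the Hilbert completion of $D$ with
$\int_A^\oplus\pi_\tau\,d\mu$.
\end{lem}

\begin{proof}
By (b) and invariance, $B_\tau(zx,zx)=B_\tau(z^*zx,x)=|z(\tau)|^2B_\tau(x,x)$.
Lemma \ref{sep} gives $B_\tau(x,x)\geq0$ almost everywhere. Let $x$ run over the
$\mathbb Q(i)$-span of a basis. We find that $B_\tau$ is positive semidefinite,
hence Hermitian, outside one null set. Then $D_\tau$ is unitarizable and of finite
length, so it is semisimple. A nonzero semisimple quotient of $I_\tau$ is $\pi_\tau$.

By (a) we get an isometry $x\mapsto(x_\tau)$ into the direct integral. If
$(y_\tau)$ is orthogonal to its image, then $\int z(\tau)(x_\tau,y_\tau)\,d\mu=0$
for all $z$ and $x$. Lemma \ref{sep} shows that $y_\tau=0$ almost everywhere.
\end{proof}

\subsection{Degenerate principal series representations}
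We return to (I) and (II). The see-saw diagrams are
\[
\xymatrix{\Sp(V)\ar@{-}[rd]&\SO(W)\times\SO(W)\ar@{-}[ld]\\
\Sp(V^+)\times\Sp(V^-)&\SO(W)}
\qquad
\xymatrix{\SO(V)\ar@{-}[rd]&\GL(W)\ar@{-}[ld]\\ \GL(V^+)&\Sp(W).}
\]
The group $H'$ contains a maximal split torus of $G'$. For $k\in\mathbb Z^{2n}$
let $t_k$ be the element of this torus with coordinates $\varpi^{k_i}$, and put
$|k|=\sum|k_i|$. Let $K_0$ be a hyperspecial subgroup of $G'$ adapted to the
torus. By \eqref{model},
\begin{equation}\label{decay}
|\ip{\omega(g)\Phi,\Phi'}|\ll q^{-d|k|},\qquad g\in K_0t_kK_0.
\end{equation}
Put $d_0=2n$ in (I) and $d_0=2n-1$ in (II), so that $d\geq d_0+1$. The Cartan
double coset of $t_k$ in $H'$ has volume $O(q^{d_0|k|})$. Therefore
\[
(\Phi,\Phi')_{H'}=\int_{H'}\ip{\omega(h)\Phi,\Phi'}\,dh
\]
converges absolutely.

\begin{lem}\label{dps}
This form is positive semidefinite. As a unitary representation of $G$, the
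corresponding completion $\cE$ of $\omega$ is as follows.
\begin{enumerate}[(I).]
\item $\cE\cong L^2(\cL_1\times\cL_2)$, where each $\cL_i$ may be taken to be
either of the two $\SO(W)$-orbits of Lagrangians in $W$.
\item $\cE\cong L^2(\Gr_{2n}(W))$, where $\Gr_{2n}(W)$ is the Grassmannian of all
subspaces of dimension $2n$.
\end{enumerate}
\end{lem}

\begin{proof}
For (II), use \eqref{model} with $\Lambda=V^+$. For injective $x$ put
$\Phi^\flat(x)=\int_{\GL(V^+)}\Phi(xh)|\det h|^d\,dh$. This is a half-density on
$\Gr_{2n}(W)$. Fubini's theorem, applied first to $|\Phi|$ and $|\Phi'|$, gives
\[
(\Phi,\Phi')_{H'}=\int\Phi^\flat(x)\overline{\Phi'(x)}\,dx
=\int_{\Gr_{2n}(W)}\Phi^\flat\,\overline{\Phi'^\flat}.
\]
Functions supported on the injective maps already give every smooth half-density.

For (I), write $\omega=\omega^+\otimes\omega^-$, where $\omega^\pm$ belongs to
$\Sp(V^\pm)\times\SO(W)$. The form is a tensor product, so it suffices to treat
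$\omega^+$. Choose complementary Lagrangians $L,L^*$ of $W$ with $L^*\in\cL_1$.
Realize $\omega^+$ on $\cS(\Hom(L,V^+))$ and put
\[
F_\Phi(g)=\int\omega^+(g)\Phi(x)\,dx,\qquad g\in\SO(W).
\]
Integration over $x$ is evaluation at $0$ in the model attached to $L^*$. So
$F_\Phi$ transforms under the stabilizer of $L^*$ by $|\det|^n$, the square root of
its modulus character. It is thus a smooth half-density on $\cL_1$.

Let $\gamma(x)$ be the alternating form on $L$ pulled back by $x$. The unipotent
radical of the stabilizer of $L$ gives a cell of full measure in $\cL_1$. On this
cell $F_\Phi$ is the Fourier transform of the push-forward $\gamma_*\Phi$. Hence
$\ip{F_\Phi,F_{\Phi'}}=\ip{\gamma_*\Phi,\gamma_*\Phi'}$.

The forms of rank $2n$ make up one open $\GL(L)$-orbit. Their preimage is the set
of surjective $x$, which has full measure, and there the fibres of $\gamma$ are
$\Sp(V^+)$-torsors. An element $a\in\GL(L)$ scales the Haar measures on the source
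and target of $\gamma$ by the same factor $|\det a|^{2n}$. Therefore, for one
normalization of $dh$ and all surjective $x$,
\[
\gamma_*\Phi(\gamma(x))=\int_{\Sp(V^+)}\Phi(hx)\,dh.
\]
Integrating against $\overline{\Phi'}$ gives
$\int_{\Sp(V^+)}\ip{\omega^+(h)\Phi,\Phi'}\,dh=\ip{F_\Phi,F_{\Phi'}}$. Finally, the
functions $\gamma_*\Phi$ include all test functions on the open orbit. So the
$F_\Phi$ are dense in $L^2(\cL_1)$.
\end{proof}

\subsection{See-saw identities}
Let $\Xi_{1/2}$ be the normalized spherical function of the principal series
$\nu^{1/2}\times\cdots\times\nu^{1/2}\rtimes\one$ of $G'$. Here we induce through
the Siegel parabolic subgroup that defines $I'_\tau$.

\begin{lem}\label{est}
The function $|\ip{\omega(g)\Phi,\Phi'}|\,\Xi_{1/2}(g)$ is integrable on $G'$. If
$\pi'_\tau$ is unitarizable and $K\subset K_0$ is an open subgroup, then all
$K$-fixed vectors $v,v'$ satisfy
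\[
|\ip{\pi'_\tau(g)v,v'}|\leq[K_0:K]^2\,\Xi_{1/2}(g)\,\|v\|\,\|v'\|.
\]
\end{lem}

\begin{proof}
Let $\Xi$ be the Harish-Chandra function of $G'$. The Iwasawa projection of
$K_0t_k$ lies in the convex hull of the Weyl orbit of $k$, so
$\Xi_{1/2}(t_k)\leq q^{|k|/2}\Xi(t_k)$. The largest coordinate of the half-sum of
positive roots of $G'$ is $d_0$. The usual estimates \cite{Wal} therefore give
$\mathrm{vol}(K_0t_kK_0)\,\Xi(t_k)\ll q^{d_0|k|}(1+|k|)^C$ for some $C$. The first
assertion follows from \eqref{decay} and $d>d_0+\frac12$.

The coefficients of $\tau$ are bounded by multiples of the Harish-Chandra function
of $\GL_{2n}$ \cite{CHH}. Integrating over $K_0$ shows that each coefficient of
$I'_\tau$, and hence of $\pi'_\tau$, is $O(\Xi_{1/2})$. We make the constant uniform
by the argument of \cite{CHH}.

Let $e_K$ be the Haar probability measure of $K$, and put $\alpha=e_K*\delta_g*e_K$.
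Then $\alpha\leq[K_0:K]^2\,e_{K_0}*\delta_g*e_{K_0}$. Choose a unit eigenvector $u$
for the largest eigenvalue of $\pi'_\tau(\alpha^**\alpha)$. We have
$g^{-1}\in K_0gK_0$, so the functional equation of spherical functions gives
\[
\|\pi'_\tau(\alpha)\|^{2j}=\ip{\pi'_\tau(\alpha^**\alpha)^ju,u}
\leq C_u\big([K_0:K]^2\,\Xi_{1/2}(g)\big)^{2j},
\]
with $C_u$ independent of $j$. Take $2j$-th roots and let $j\to\infty$.
\end{proof}

For unitarizable $\pi'_\tau$ we can now define a form on $\omega\otimes\pi'_\tau$ by
\begin{equation}\label{Z}
Z_\tau(\Phi\otimes v,\Phi'\otimes v')
=\int_{G'}\ip{\omega(g)\Phi,\Phi'}\ip{\pi'_\tau(g)v,v'}\,dg.
\end{equation}

\begin{prop}[See-saw identity]\label{seesaw}
Suppose that $L^2(H'\bs G')\cong\int_\cT^\oplus\pi'_\tau\,d\mu$. Then
\[
\cE\cong\int_A^\oplus\pi_\tau\,d\mu,\qquad A=\{\tau:Z_\tau\neq0\}.
\]
\end{prop}

\begin{proof}
For $\alpha\in\cS(G')$ put $f_\alpha(x)=\int_{H'}\alpha(hx)\,dh$. Let
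$f_{\alpha,\tau}$ be its components in the direct integral. Since $\cS(G')$ has
countable dimension, for almost all $\tau$ the map $\alpha\mapsto f_{\alpha,\tau}$
is an equivariant surjection onto the smooth vectors of $\pi'_\tau$. Unfolding the
inner product on $H'\bs G'$ gives
\begin{align*}
(\omega(\alpha)\Phi,\omega(\alpha')\Phi')_{H'}
&=\int_{G'}\ip{\omega(g)\Phi,\Phi'}\ip{gf_\alpha,f_{\alpha'}}\,dg\\
&=\int_\cT Z_\tau(\Phi\otimes f_{\alpha,\tau},\Phi'\otimes f_{\alpha',\tau})\,d\mu(\tau).
\end{align*}
The last interchange is allowed by Lemma \ref{est}, because
$\int\|f_{\alpha,\tau}\|\,\|f_{\alpha',\tau}\|\,d\mu<\infty$.

The left side defines a positive semidefinite form on $D=\omega\otimes\cS(G')$ with
completion $\cE$. In its first variable, the integrand on the right factors through
the surjection $D\to(\omega\otimes\pi'_\tau)_{G'}$. Now apply Lemmas \ref{theta}
and \ref{rec}.
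\end{proof}

\section{Proof of Theorem \ref{main}}

We first prove some facts about the Siegel cases.

\subsection{Vector spaces}\label{spaces}
Let $V$ be the space defining $G$. Choose a Witt basis
$e_1,\dots,e_r,e_1^*,\dots,e_r^*$ as follows.
\begin{itemize}
\item In case (Sp), $r=2n$ and $V=V^+\perp V^-$. The vectors $e_i,e_i^*$ lie in
$V^+$ for odd $i$ and in $V^-$ for even $i$.
\item In case (SO), $r=2n$ and $V^\pm$ are complementary Lagrangians. We take
$e_i\in V^+$ and $e_i^*\in V^-$ for odd $i$, and the reverse for even $i$.
\item In case (U), $r=n$ and $V=V^+\otimes_FE$, where $V^+$ is symplectic and
$H=\Sp(V^+)$. The basis lies in $V^+$.
\end{itemize}
Let $P=MU$ be the stabilizer of $\Lambda=\mathrm{span}(e_1,\dots,e_r)$, with
$M=\GL(\Lambda)$. Then $P_H=H\cap P=M_HU_H$ is parabolic in $H$, and $M_H\bs M=Y$.
In the three cases the pair $(\delta_P,\delta_{P_H})$ is $(\nu^{2n+1},\nu^{n+1})$,
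$(\nu^{2n-1},\nu^n)$ and $(\nu^n,\nu^{(n+1)/2})$. Thus
\begin{equation}\label{modulus}
\delta_{P_H}=\delta_P^{1/2}\nu^{1/2}\quad\text{on }M_H.
\end{equation}
Since $P_H\bs H$ is compact, the orbit $P_H\bs P$ is closed in $X$. Together with
\eqref{modulus}, this shows that \eqref{radon} defines a $G$-map
$R:\cS(X)\to\Ind_P^G(\cS(Y)\nu^{-1/2})$.

Let $V_i$ be spanned by the $e_k,e_k^*$ with $k\geq i$. Let $G_i\subset G$ be the
corresponding group, and put $H_i=H\cap G_i$. The stabilizer of $e_i$ in $G_i$ is
$Q_i=G_{i+1}\ltimes U_i$, with $U_i$ unipotent. For $u\in U_i$ and $y\in V_{i+1}$
write $uy=y+c_u(y)e_i$. Fix a nontrivial character $\psi$ of $F$, or of $E/F$ in
case (U). For $i<r$ let $V_{i+1}^\circ=V_{i+1}\cap V^\pm$, with the sign for which
$e_{i+1}\in V^\pm$. One reads off the following facts from the basis.
\begin{itemize}
\item $H\cap Q_i=H_{i+1}\ltimes(H\cap U_i)$, and $U_r\subset H$.
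\item For $i<r$ the quotient $A_i=(H\cap U_i)\bs U_i$ is a nonzero vector group.
The pairing $\psi(c_u(y))$ identifies its dual with $V_{i+1}^\circ$.
\item $H_{i+1}$ is transitive on $V_{i+1}^\circ\setminus\{0\}$, and the stabilizer
of $e_{i+1}$ is $H\cap Q_{i+1}$.
\end{itemize}
The same facts hold for $(M,M_H)$ in place of $(G,H)$, with
$V_i=\mathrm{span}(e_i,\dots,e_r)$ and $G_i=\GL(V_i)$. In both settings put
$N_i=U_1\cdots U_i$. Let $\psi_N$ be the character of $N_r$ given by
$\psi(c_u(e_{i+1}))$ on $U_i$ for $i<r$, and trivial on $U_r$.

\subsection{Whittaker functionals}\label{whit}
Let $C^\infty(X)$ be the space of functions on $X$ that are fixed by some compact
open subgroup. The next lemma holds both for $(G,H)$ and for $(M,M_H)$.

\begin{lem}\label{unfold}
For $f\in C^\infty(X)$ there are functions $f_0=f,f_1,\dots,f_{r-1}$ on $G$. They
depend linearly on $f$, commute with right translation, and satisfy the following.
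\begin{enumerate}[(a).]
\item $f_i$ transforms on the left under $H\cap Q_{i+1}$ by a positive character.
\item Away from $0$, the Fourier transform of the function $u\mapsto f_{i-1}(ug)$
on $A_i$ is locally constant. Its value at $h^{-1}e_{i+1}$, for $h\in H_{i+1}$, is
a positive multiple of $f_i(hg)$.
\item For each compact open subgroup $K$, the form $f\mapsto f_i(1)$ on
$C^\infty(X)^K$ is a finite linear combination of point evaluations.
\item If $f\in\cS(X)$, then
$f_i(1)=\int_{(H\cap N_i)\bs N_i}f(u)\overline{\psi_N(u)}\,du$.
\end{enumerate}
For $(G,H)$ of type (Sp) or (U), the character in (a) and the multiple in (b) are $1$.
\end{lem}

\begin{proof}
Suppose that $f_{i-1}$ has been defined and is fixed by $K$. A positive character is
trivial on compact and on unipotent subgroups. Hence $u\mapsto f_{i-1}(ug)$ is a
function on $A_i$, and it is invariant under $K'=H_{i+1}\cap gKg^{-1}$. Its Fourier
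transform is a $K'$-invariant distribution. All nonzero $K'$-orbits in
$V_{i+1}^\circ$ are open, so this distribution is a constant function on each of
them. Define $f_i(g)$ to be its value at $e_{i+1}$. Explicitly,
\[
f_i(g)=\int_{\mathfrak a}f_{i-1}(ug)\overline{\psi_N(u)}\,du
\]
for any lattice $\mathfrak a\subset A_i$ with
$e_{i+1}+\mathfrak a^\perp\subset K'e_{i+1}$. This is a finite sum whose points and
coefficients depend only on $K$ and $g$, which proves (c).

The substitution $u\mapsto huh^{-1}$ proves (a) and (b). Its Jacobian is $1$ when
$H_{i+1}$ is a product of symplectic groups. Orbits of unipotent groups in $X$ are
closed. So the integrand in (d) has compact support, and (d) follows by
integrating in stages.
\end{proof}

Put $w(f)=f_{r-1}(1)$, and let $w^Y$ be the analogous form on $C^\infty(Y)$. By (d),
for compatible measures,
\begin{equation}\label{wR}
w(f)=w^Y(Rf(1)),\qquad f\in\cS(X).
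\end{equation}

\begin{lem}\label{wtau}
The linear form $w_\tau=w^Y\circ i_\tau$ on $\tau$ is nonzero.
\end{lem}

\begin{proof}
We work with $(M,M_H)$. If $w_\tau=0$, there is a least $i$, with $1\leq i<r$, such
that $f_i=0$ for every $f\in i_\tau(\tau)$. Then $\lambda(f)=f_{i-1}(1)$ is nonzero
on $i_\tau(\tau)$. By Lemma \ref{unfold}(b), the Fourier transform of
$u\mapsto f_{i-1}(u)$ is supported at $0$. So $\lambda$ is $U_i$-invariant on
$i_\tau(\tau)$.

By Lemma \ref{unfold}(c), any equivariance of $\lambda$ on $\cS(Y)$ persists on
$C^\infty(Y)$. In particular $\lambda$ is $(N_{i-1},\psi_N)$-equivariant. Hence it
factors through the Jacquet module of $\tau$ for the stabilizer of
$\Lambda_0=\mathrm{span}(e_1,\dots,e_i)$.

The element $z_t$ of (T) lies in $M_H$ and fixes $\psi_N|_{N_{i-1}}$. So it acts on
$\lambda$ by its Jacobian on $(M_H\cap N_{i-1})\bs N_{i-1}$. This Jacobian is
$|t|^{(i-1)(r-i)/2}$, where in case (U) we use the absolute value of $E$. In case
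(U) this is immediate. In the other cases the exponent counts the pairs $(k,l)$ of
opposite parity with $k<i<l\leq r$. These are half of all pairs, because one of
$i-1$ and $r-i$ is even.

The modulus character at $z_t$ is $|t|^{i(r-i)}$. So the normalized exponent is
$-(r-i)/2<0$, contrary to (T).
\end{proof}

\begin{lem}\label{inj}
In cases (Sp) and (U), if $f\in C^\infty(X)\cap L^2(X)$ and $f_{r-1}=0$, then $f=0$.
\end{lem}

\begin{proof}
The groups $Q_i$ and $H\cap Q_i$ are unimodular in these cases. We claim that
\begin{equation}\label{finite}
\int_{(H\cap Q_i)\bs Q_i}|f_{i-1}(xg)|^2\,dx<\infty\qquad(g\in G,\ 1\leq i\leq r).
\end{equation}
Let $\mathfrak L$ be a lattice in $V$. Since
$(H\cap Q_1)\bs H\cong V^+\setminus\{0\}$,
\[
\int_{(H\cap Q_1)\bs G}|f(g)|^2\,\one_{\mathfrak L}(g^{-1}e_1)\,dg
=\int_X|f(g)|^2\,\mathrm{vol}(V^+\cap g\mathfrak L)\,dg.
\]
On $V^+\cap g\mathfrak L$ the symplectic form takes values in a fractional ideal
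independent of $g$. Hence these volumes are bounded, and the integral is finite.
On the left, integrate first over $(H\cap Q_1)\bs Q_1$. The inner integral is
locally constant in $g$, so it is finite whenever $g^{-1}e_1\in\mathfrak L$. As
$\mathfrak L$ is arbitrary, \eqref{finite} holds for $i=1$.

Assume \eqref{finite} for some $i<r$. Its left side equals
\[
\int_{H_{i+1}\bs G_{i+1}}\int_{A_i}|f_{i-1}(uxg)|^2\,du\,dx.
\]
By local constancy every inner integral is finite. By Parseval's formula and Lemma
\ref{unfold}(b), the double integral equals
$\int_{(H\cap Q_{i+1})\bs G_{i+1}}|f_i(xg)|^2\,dx$. Local constancy now gives
\eqref{finite} for $i+1$. The same equality shows that $f_i=0$ implies $f_{i-1}=0$.
Descending from $i=r-1$ proves the lemma.
\end{proof}

\subsection{The Radon transform}
For $\alpha\in\cS(G)$ put $\alpha^*(g)=\overline{\alpha(g^{-1})}$. By Lemma
\ref{unfold}(c) there is a unique $j\alpha\in\cS(X)$ such that
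\[
\ip{f,j\alpha}=w(\alpha^*f),\qquad f\in C^\infty(X).
\]
Let $L^2_0(X)$ be the closure of $j(\cS(G))$ in $L^2(X)$.

\begin{prop}\label{lower}
In all three Siegel cases, $L^2_0(X)\cong\int_\cT^\oplus\pi_\tau\,d\mu$. More
precisely, there is a constant $c>0$ such that $c\ip{J_\tau^{-1}\cdot,\cdot}$ is an
inner product on $\pi_\tau\subset I(\tau,-\frac12)$ for almost all $\tau$. For these
inner products there is a unitary isomorphism that sends the orthogonal projection
of $f\in\cS(X)$ to $(R_\tau f)_\tau$.
\end{prop}

\begin{proof}
\emph{Step 1: decomposing the inner product.}
Define $\alpha_\tau\in I(\tau,\frac12)$ by
\[
\ip{v',\alpha_\tau}=w_\tau\big((\alpha^*v')(1)\big),\qquad v'\in I(\tau,-\tfrac12).
\]
Both $\alpha\mapsto j\alpha$ and $\alpha\mapsto\alpha_\tau$ are equivariant for left
translation. Evaluation at $1$ maps each nonzero submodule of $I(\tau,-\frac12)$ onto
$\tau$. So Lemma \ref{wtau} implies that $\alpha\mapsto\alpha_\tau$ is surjective.

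On functions fixed by a given compact open subgroup, $w^Y$ is the inner product with
an element of $\cS(Y)$. Hence \eqref{PY} gives the absolutely convergent formula
$w^Y(\xi)=\int w_\tau(p_\tau\xi)\,d\mu$ for $\xi\in\cS(Y)$. Apply this and
\eqref{wR} to $\alpha^*f$, and take complex conjugates. We obtain
\begin{equation}\label{key}
\ip{j\alpha,f}=\int_\cT\ip{\alpha_\tau,R_\tau f}\,d\mu(\tau),\qquad f\in\cS(X).
\end{equation}
Thus Lemma \ref{rec} applies to $D=\cS(G)$, with the form $\ip{j\alpha,j\beta}$ and
with $B_\tau(\alpha,\beta)=\ip{\alpha_\tau,R_\tau j\beta}$. In particular, for almost
all $\tau$,
\begin{equation}\label{herm}
\ip{\alpha_\tau,R_\tau j\beta}=\ip{R_\tau j\alpha,\beta_\tau}.
\end{equation}
So $R_\tau j\alpha$ depends only on $\alpha_\tau$. The space
$\Hom_G(I(\tau,\frac12),I(\tau,-\frac12))$ is spanned by $J_\tau$. Therefore
\[
R_\tau j\alpha=b(\tau)J_\tau\alpha_\tau
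\]
for a scalar $b(\tau)$.

\emph{Step 2: computing $b(\tau)$.}
Let $R_\tau^*:I(\tau,\frac12)\to C^\infty(X)$ be the adjoint of $R_\tau$. Using
\eqref{modulus} to unfold $\ip{R_\tau f,v}$ to an integral over $P_H\bs G$, we see
that $R_\tau^*v(g)$ is the integral of $\ell_\tau(v(hg))$ over $P_H\bs H$. Passing to
the big cell of $H$ gives
\[
R_\tau^*v(g)=c^{-1}\int_{U_H}\ell_\tau(v(w_0ug))\,du,
\]
with $c>0$ independent of $\tau$. In \eqref{herm}, put $v=\alpha_\tau$ and let $\beta$
be the idempotent of a small compact open subgroup. This yields
\begin{equation}\label{b}
w(R_\tau^*v)=b(\tau)\,w_\tau(J_\tau v(1)).
\end{equation}

Now take $v$ supported in the open cell $Pw_0U$, and put $f=R_\tau^*v$. The function
$u\mapsto v(w_0ua)$ has compact support in $U$, locally uniformly in $a\in M$. So the
support of $f$ on $P_H\bs P$ is proper over $Y$. Formula \eqref{radon} then makes
sense for $Rf(1)$. Combining the integrals over $U_H$ and $U_H\bs U$ gives
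\[
Rf(1)=c^{-1}\,i_\tau(J_\tau v(1)).
\]
Identity \eqref{wR} holds for this $f$. Indeed, let $K$ fix $f$, and multiply $f$ by
the characteristic function of a large compact $K$-stable set. By properness and
Lemma \ref{unfold}(c), neither side of \eqref{wR} changes. Hence
\[
w(R_\tau^*v)=c^{-1}w_\tau(J_\tau v(1)).
\]
For such $v$, the vector $J_\tau v(1)$ can be any element of $\tau$. Comparing with
\eqref{b} and using Lemma \ref{wtau}, we get $b(\tau)=c^{-1}$.

\emph{Step 3: conclusion.}
It follows that $B_\tau\neq0$ for almost all $\tau$. By Lemma \ref{rec}, the map
$j\alpha\mapsto(R_\tau j\alpha)_\tau$ extends to a unitary isomorphism of $L^2_0(X)$
onto $\int_\cT^\oplus\pi_\tau\,d\mu$, for the stated inner products. Let
$(f^\tau)_\tau$ be the image of the projection of $f\in\cS(X)$. Then
$\ip{j\alpha,f}=\int\ip{\alpha_\tau,f^\tau}\,d\mu$. Compare this with \eqref{key},
replace $\alpha$ by $z\alpha$, and use Lemma \ref{sep}. We obtain $f^\tau=R_\tau f$
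almost everywhere.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}
We treat the spaces in the following order:
\begin{itemize}
\item case (i) with $m=n$, and case (iv), in (A);
\item case (iii) in (B);
\item case (ii) in (C);
\item case (i) with $m>n$ in (D).
\end{itemize}

\begin{enumerate}[(A).]
\item A smooth vector $f$ orthogonal to $L^2_0(X)$ satisfies $w(\alpha^*f)=0$ for all
$\alpha$. This means that $f_{r-1}=0$. In cases (Sp) and (U), Lemma \ref{inj} gives
$f=0$. So $L^2(X)=L^2_0(X)$, and Proposition \ref{lower} proves the theorem in these
cases.

\item Write $X_N=\GL_N\bs\SO_{2N}$ and consider the pair (I). By (A) and Proposition
\ref{seesaw},
\begin{equation}\label{EA}
\cE\cong\int_A^\oplus\pi_\tau\,d\mu
\end{equation}
for some $A\subset\cT$, with $\pi_\tau$ as in (iii). We apply Lemma \ref{dps} in two ways.

First take $\cL_1\neq\cL_2$. Since $2n+1$ is odd, the transversal pairs form an open
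orbit of full measure, with stabilizer $\GL_{2n+1}$. Hence $\cE\cong L^2(X_{2n+1})$.

Next take $\cL_1=\cL_2$. Almost every pair now meets in a line $\mathsf l$. The pairs
meeting in $\mathsf l$ correspond to the transversal pairs of Lagrangians in one
family of $\mathsf l^\perp/\mathsf l$. For the right choice of $\cL_1$, this fibre is
$X_{2n}$. The stabilizer of $\mathsf l$ acts on it through $\SO_{4n}$. Hence
\begin{equation}\label{Eind}
\cE\cong\one_{\GL_1}\rtimes L^2(X_{2n}).
\end{equation}

Let $\sigma_\tau$ be the Langlands quotient of case (ii). By Proposition \ref{lower},
$\cE$ contains
\[
\cE_0=\one_{\GL_1}\rtimes L^2_0(X_{2n})
\cong\int_\cT^\oplus(\one_{\GL_1}\rtimes\sigma_\tau)\,d\mu.
\]
The $\pi_\tau$ are irreducible and pairwise inequivalent. So under \eqref{EA} the
subrepresentation $\cE_0$ equals $\int_{A_0}^\oplus\pi_\tau\,d\mu$ for a Borel set
$A_0\subset A$. The spectral projection onto the infinitesimal characters in
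$\chi(\cT\setminus A_0)$ therefore vanishes on $\cE_0$. But
$\one_{\GL_1}\rtimes\sigma_\tau$ is nonzero and has infinitesimal character
$\chi(\tau)$. So $\mu(\cT\setminus A_0)=0$. In particular $A$ has full measure, which
proves case (iii).

\item The last argument also gives $\cE_0=\cE$. By \eqref{Eind}, the orthogonal
complement of $L^2_0(X_{2n})$ in $L^2(X_{2n})$ induces to zero, so it is zero.
Proposition \ref{lower} now proves case (ii).

\item Consider the pair (II), for any $m\geq n$. The nondegenerate subspaces form an
open $\Sp(W)$-orbit of full measure in $\Gr_{2n}(W)$, with stabilizer
$\Sp_{2n}\times\Sp_{2m}$. By (C), Lemma \ref{dps} and Proposition \ref{seesaw},
\[
L^2(\Sp_{2n}\times\Sp_{2m}\bs\Sp_{2n+2m})\cong\int_{A(m)}^\oplus\pi_\tau\,d\mu,
\]
where $A(m)$ is the set on which \eqref{Z} is nonzero. Comparison with (A) shows that
$A(n)$ has full measure. It remains to prove that $A(m)\subset A(m+1)$.

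Replacing $m$ by $m+1$ tensors $\omega|_{\SO(V)}$ with the natural representation on
$\cS(V)$. Fix a lattice $\mathfrak L\subset V$ of volume $1$. Then
\[
g\longmapsto\ip{g\one_{\mathfrak L},\one_{\varpi^{-k}\mathfrak L}}
=\mathrm{vol}(g\mathfrak L\cap\varpi^{-k}\mathfrak L)
\]
is a coefficient of $\cS(V)$. It is bounded by $1$ and tends pointwise to $1$ as
$k\to\infty$. By dominated convergence, every integral \eqref{Z} for $m$ is a limit of
such integrals for $m+1$. This gives the inclusion.
\end{enumerate}
The proof of Theorem \ref{main} is complete. Parts (A) and (C) show that
$L^2_0(X)=L^2(X)$ in all the Siegel cases. So Theorem \ref{explicit} follows from
Proposition \ref{lower}.\qed

\begin{coro}\label{cor}
Let $X$ be as in Theorem \ref{main}. The irreducible subrepresentations of $L^2(X)$ are
exactly the $\pi_\tau$ with $\tau$ discrete, and each occurs once. The conjecture
\cite[Conjecture 16.2.2]{SV} holds in cases (i)--(iii), and its quasi-split analogue
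holds in case (iv).
\end{coro}

\begin{proof}
The atoms of $\mu$ are the discrete $\tau$, and the $\pi_\tau$ are pairwise
inequivalent. This gives the first assertion. Table \ref{tab} lists the Arthur
parameter $\psi_\tau=\iota_X\circ(\phi_\tau\times\mathrm{id})$, where $S_k$ is the
irreducible $k$-dimensional representation of the Arthur $\SL_2(\C)$. By the definition
of $I_\tau$, the $L$-parameter of $\pi_\tau$ is the one associated with $\psi_\tau$. An
Arthur packet contains the $L$-packet of its associated $L$-parameter
\cite[Proposition 7.4.1]{Art}, \cite[Proposition 8.4.1]{Mok}. As usual, packets of even
orthogonal groups are taken up to the outer automorphism. The second assertion follows.
\end{proof}

\begin{table}[h]
\renewcommand*{\arraystretch}{1.4}
\caption{The spectrum of $L^2(X)$}\label{tab}
\begin{tabular}{|c|c|c|}
\hline
$X$&$\phi_\tau$&Arthur parameter $\psi_\tau$\\ \hline
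$\Sp_{2n}\times\Sp_{2m}\bs\Sp_{2n+2m}$&symplectic, of dimension $2n$&
$\phi_\tau\boxtimes S_2\oplus\one\boxtimes S_{2(m-n)+1}$\\ \hline
$\GL_{2n}\bs\SO_{4n}$&symplectic, of dimension $2n$&$\phi_\tau\boxtimes S_2$\\ \hline
$\GL_{2n+1}\bs\SO_{4n+2}$&symplectic, of dimension $2n$&
$\phi_\tau\boxtimes S_2\oplus\one\oplus\one$\\ \hline
$\Sp_{2n}\bs\UU_{n,n}$&conjugate-orthogonal, of dimension $n$&$\phi_\tau\boxtimes S_2$\\ \hline
\end{tabular}
\end{table}

\begin{rem}\label{AIII}
The argument in (B) also reduces the second family in \eqref{four} to Theorem
\ref{known}. Let $m>n$ and take Grassmannians in $F^{n+m}$. The unitary representations
$L^2(\Gr_n)$ and $L^2(\Gr_m)$ of $\GL_{n+m}$ are isomorphic. Comparing the open orbits
in $\Gr_n\times\Gr_m$ and $\Gr_n\times\Gr_n$ gives
\[
L^2(\GL_n\times\GL_m\bs\GL_{n+m})\cong L^2(Y)\times\one_{\GL_{m-n}}
\cong\int_\cT^\oplus\tau\times\one_{\GL_{m-n}}\,d\mu(\tau).
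\]
So the conjecture holds for all four families in \eqref{four}.
\end{rem}

\begin{rem}
We have not treated the forms $\Sp_{2n}(E)\bs\Sp_{4n}(F)$ and $\UU_N\bs\SO_{2N}$, or the
quaternionic forms. The transitivity used in \S\ref{spaces} is not available for them,
so they would need another starting point for the see-saw argument.
\end{rem}

\end{document}
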